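\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Eb}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bG}{\overline\Gamma}
\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}

\title{Coalescence and the Brownian forest\\ for diffusive biased walks on groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

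\begin{document}
\maketitle

\begin{abstract}
The range of a diffusive biased walk on a Galton--Watson tree converges to the Brownian forest, and vertices sampled in its small generations coalesce near the root. We prove both facts on the Cayley graph of every non-elementary hyperbolic group, for every finite generating set, where the walk has no branching property. We treat Lyons' biased walk at its critical bias, and a randomly biased walk whose potential is the Green distance of a random conductance model. The cascade measure is replaced by a measure equivalent to the Patterson--Sullivan measure in the first case, and by harmonic measure in the second. For the second walk, the invariance principle, the law of large numbers for the range and the description of small generations hold on every finitely generated non-amenable group, with the Poisson boundary as limiting space.
\end{abstract}

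\section{Introduction}

\subsection{Biased walks on Cayley graphs}

Let $\Gamma$ be a group with identity $o$ and a finite symmetric generating set $S\not\ni o$. Its Cayley graph has edges $\{x,xs\}$, $s\in S$, and distance $d$. We write $|x|=d(o,x)$ and $\Gamma_k=\{x:|x|=k\}$. Given conductances $c$ on the edges, put $\pi(x)=\sum_yc(x,y)$ and let $X=(X_k)$ be the Markov chain with transition probabilities $c(x,y)/\pi(x)$. It starts from $x$ under $\P_x$, and from $o$ if nothing is specified. We consider two models. In both, $c(x,y)$ is comparable to $e^{-vH(x)}$ for a \emph{height} $H$ and a constant $v>0$.

\medskip\noindent\textbf{Model 1 (word metric).} The group is non-elementary hyperbolic, with growth rate $b=\lim(\#\Gamma_k)^{1/k}$, and
\[
H(x)=|x|,\qquad v=\log b,\qquad c(x,y)=b^{-\min(H(x),H(y))}.
\]
Each neighbour closer to $o$ has weight $b$ and each other neighbour has weight $1$. This is the $\lambda$-biased, or homesick, walk with $\lambda=b$. R.~Lyons \cite{Ly} proved that $b$ separates transience from recurrence; see also \cite{LPP}.

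\medskip\noindent\textbf{Model 2 (random Green metric).} The group is non-amenable. Let $a=(a(x,y))$ be random conductances with values in a fixed compact subset of $(0,\infty)$, whose law is invariant and ergodic under left translations. Let $Z$ be the associated walk, $a(x)=\sum_ya(x,y)$, and let $g(x)$ be the probability that $Z$, started from $x$, visits $o$. Put
\[
H=-\log g,\qquad v=1,\qquad c(x,y)=a(x,y)\,\frac{e^{-H(x)}-e^{-H(y)}}{H(y)-H(x)},
\]
the fraction being $e^{-H(x)}$ when $H(x)=H(y)$. All statements on this model are quenched: they hold for almost every $a$.

\medskip
On a free group with its free generators, and with $a\equiv1$, both models give the critically biased walk on a regular tree.

Much is known on trees. Y.~Peres and O.~Zeitouni \cite{PZ} showed that the height of the critically biased walk on a Galton--Watson tree converges to a reflected Brownian motion, and A.~Dembo and N.~Sun \cite{DS} treated multi-type trees. E.~A\"id\'ekon and L.~de Raph\'elis \cite{AR} proved that the range converges to the Brownian forest, also for random biases in the diffusive regime; see \cite{Du} for an earlier result on regular trees. A.~Kagan \cite{K1} showed that vertices sampled in small generations of the range coalesce near the root, with a law governed by the additive martingale of the environment. He then proved \cite{K2} that in critical generations two vertices coalesce either near the root or at a macroscopic height.

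These descriptions of the range use the tree in an essential way. Hitting probabilities are explicit, and edge local times form a multi-type branching process. Neither fact survives when the graph has cycles. It is natural to ask whether the conclusions do. In the related setting of Brownian loops, X.~Chen and G.~Miermont \cite{CM} proved convergence to the Brownian tree in real hyperbolic space, and expected the same in nearly homogeneous spaces of negative curvature. We give a positive answer for biased walks on all hyperbolic groups. We know of no earlier scaling limit or sampling theorem for the range of these walks beyond trees.

\subsection{Genealogy of vertices sampled in the range}

The substitute for the generation of the most recent common ancestor is the Gromov product
\[
(x|y)_w=\tfrac12\big(d(w,x)+d(w,y)-d(x,y)\big),\qquad (x|y)=(x|y)_o .
\]
The group is hyperbolic if, for some integer $\delta\ge1$,
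\begin{equation}\label{hyp}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta\qquad\text{for all }x,y,z,w.
\end{equation}
After enlarging $\delta$, every geodesic from $x$ to $y$ has a vertex within distance $(x|y)_w+\delta$ of $w$. We denote by $\bG=\Gamma\cup\partial\Gamma$ the Gromov compactification. Two sequences converging to points of $\partial\Gamma$ have the same limit if their Gromov product tends to infinity, and their Gromov product stays bounded if the limits differ.

Let $\cR_n=\{X_0,\dots,X_n\}$ be the range. Let $T_x$ and $T_x^+$ be the first time $k\ge0$, respectively $k\ge1$, at which $X_k=x$, and let $T^n$ be the $n$-th return time to $o$. The walk is null recurrent in both models (Lemma \ref{occ}). As in \cite{K1}, we study samples from a finite set $\cD$ through
\[
\mathcal A^k(\cD,f)=\sum_{x_1,\dots,x_k\in\cD\text{ distinct}}f(x_1,\dots,x_k).
\]

On a hyperbolic group our limits are expressed through the following data, constructed in Proposition \ref{P1} and Lemma \ref{escape}. The environment seen far from $o$ splits into finitely many ergodic \emph{phases} $j=1,\dots,p$. Phase $j$ has a diffusion coefficient $\sigma_j>0$, an escape probability $\rho_j>0$, and a non-zero finite measure $\mu_j$ on $\partial\Gamma$ without atoms.
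\begin{itemize}
\item In Model 1, a linear combination of the $\mu_j$ with positive coefficients equals the Patterson--Sullivan measure $\nu=\lim_{L}L^{-1}\sum_{|x|\le L}b^{-|x|}\delta_x$. We put $\gamma=1$.
\item In Model 2, $p=1$ and $\mu_1$ is a multiple of harmonic measure, the quenched law of $\lim Z_k$. We put $\gamma=\lim|Z_k|/H(Z_k)$. The constants $\sigma_1,\rho_1,\gamma$ are deterministic.
\end{itemize}

\subsection{The small generations}

A \emph{window} is a set $D=\{x:\ell\le H(x)\le L\}$ with integers $0\le\ell\le L$, $L\ge1$. Its width is $w=L-\ell+1$. In Model 2 we require $\ell\le L/2$. A sequence of windows $D_n$ is \emph{admissible} if $L_n\to\infty$ and, in Model 1, either $w_n\to\infty$ or every $w_n$ is a multiple of a period $\mathfrak d(\Gamma,S)$ defined in subsection \ref{sword}. It consists of \emph{small generations} if, in addition,
\begin{equation}\label{small}
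ne^{-v\ell_n}\to0\qquad\text{and}\qquad L_n/n\to0 .
\end{equation}
We then put $\cD_n=\cR_{T^n}\cap D_n$.

\begin{theo}\label{Tsmall}
Let $\Gamma$ be non-elementary hyperbolic. In either model, for admissible windows satisfying \eqref{small}, every $k\ge1$ and every continuous $f:\bG^k\to\R$, in probability,
\[
\frac{\mathcal A^k(\cD_n,f)}{(nw_n)^k}\longrightarrow\int f\,d\widehat\mu^{\otimes k},\qquad\text{where }\ \widehat\mu=\frac1{\pi(o)}\sum_{j=1}^p\rho_j\mu_j .
\]
\end{theo}

\begin{coro}[Coalescence in the remote past]\label{Csmall}
A uniform sample of $k$ distinct vertices of $\cD_n$ converges in law to $k$ independent points of $\partial\Gamma$ with law proportional to $\widehat\mu$. The Gromov products of distinct sampled vertices are tight.
\end{coro}

\subsection{The critical generations}

Let $B$ be a standard reflected Brownian motion started at $0$. Give its excursions independent marks $(\xi,j)\in\partial\Gamma\times\{1,\dots,p\}$ with law proportional to $\sigma_j\mu_j(d\xi)$. Let $(\xi_t,J_t)$ be the mark of the excursion containing $t$, and put
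\[
h_t=\gamma\,\sigma_{J_t}B_t,\qquad d_h(s,t)=h_s+h_t-2\min_{[s,t]}h\qquad(0\le s\le t\le1).
\]
The marked process is a Walsh Brownian motion \cite{BPY}. Let $\mathcal T_h$ be the real tree $[0,1]/\{d_h=0\}$, endowed with the image of the measure $\rho_{J_t}dt$. When $p=1$ it is the usual Brownian forest, up to constant factors.

\begin{theo}\label{Tcrit}
Let $\Gamma$ be non-elementary hyperbolic. In either model, the following convergences hold jointly in law.
\begin{enumerate}
\item[(i)] $(|X_{\lfloor nt\rfloor}|/\sqrt n)_{t\le1}$ converges uniformly to $h$.
\item[(ii)] $n^{-1}\sum_{x\in\cR_n}\delta_{(T_x/n,\,x)}$ converges to $\rho_{J_t}\,dt\,\delta_{\xi_t}(d\xi)$ on $[0,1]\times\bG$.
\item[(iii)] $\cR_n$, with the distance $d/\sqrt n$ and mass $1/n$ at each vertex, converges to $\mathcal T_h$ in the Gromov--Hausdorff--Prokhorov sense.
\end{enumerate}
Moreover, there is a constant $C$ such that almost surely, for all large $n$,
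\begin{equation}\label{treeapprox}
\max_{k\le l\le n}\Big|(X_k|X_l)-\min_{k\le i\le l}|X_i|\Big|\le C\log n .
\end{equation}
\end{theo}

\begin{coro}[Genealogy of the whole range]\label{Ccrit}
Sample distinct vertices $\cX_1,\dots,\cX_k$ uniformly in $\cR_n$. Given the marked process, let $U_1,\dots,U_k$ be independent with density proportional to $\rho_{J_t}$ on $[0,1]$. Jointly in law, $\cX_i\to\xi_{U_i}$ and $(\cX_i|\cX_{i'})/\sqrt n$ converges to the minimum of $h$ between $U_i$ and $U_{i'}$. Furthermore,
\[
\lim_{\eps\to0}\limsup_{n\to\infty}\P_o\big(1/\eps\le(\cX_1|\cX_2)\le\eps\sqrt n\big)=0 .
\]
If $p=1$, coalescence near the root and coalescence at a macroscopic height each have limiting probability $1/2$.
\end{coro}

\begin{remark}
Several phases can occur in Model 1. Take $\Gamma=(\mathbb Z/3)*(\mathbb Z/4)$, generated by the words of one or two syllables. Far from $o$, a vertex has a single lower neighbour exactly when its number of syllables is even. The generator leading to that neighbour then reveals the factor in which the word starts. This is a non-constant invariant of the limiting environment.
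\end{remark}

\subsection{General non-amenable groups}

In Model 2, hyperbolicity is needed only for the geometry of the range. The limits
\[
\mathbf h=\lim_k\frac{H(Z_k)}k,\qquad \bar c=\lim_k\frac1k\sum_{i<k}\frac{\pi(Z_i)}{a(Z_i)g(Z_i)}
\]
exist and are positive constants (subsection \ref{sgreen}). When $a\equiv1$, $\mathbf h$ is the Avez entropy of simple random walk \cite{BHM}.

\begin{theo}\label{Tgen}
Consider Model 2 on any finitely generated non-amenable group.
\begin{enumerate}
\item[(i)] $(H(X_{\lfloor nt\rfloor})/\sqrt n)_{t\ge0}$ converges in law, locally uniformly, to $\sigma_1B$, where $\sigma_1^2=2\mathbf h/\bar c$.
\item[(ii)] $\#\cR_n/n$ converges in probability to a deterministic constant $\rho_1>0$.
\item[(iii)] There is $\kappa(a)>0$ such that, for admissible windows satisfying \eqref{small} and every bounded $F:\Gamma\to\R^m$ harmonic for $Z$, the measure $(nw_n)^{-1}\sum_{x\in\cD_n}\delta_{F(x)}$ converges in probability to $\kappa(a)$ times the quenched law of $\lim_kF(Z_k)$, with $Z_0=o$.
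\end{enumerate}
\end{theo}

Part (iii) says that vertices sampled in small generations behave like independent points of the Poisson boundary of $Z$.

\begin{remark}
These theorems do not contain those on Galton--Watson trees, whose degrees and biases may be unbounded. We use the distance of the Cayley graph, and do not treat the intrinsic distance of the trace. In Model 1 we have no closed formula for $\sigma_j$ or $\rho_j$.
\end{remark}

Reversibility takes the place of the branching property. It bounds the probability of returning to a vertex after a descent, which gives both the volume of the range and \eqref{treeapprox}. Together with a Poincar\'e inequality, it also determines how the walk crosses the region near $o$, where there is no stationarity.

Several tools are borrowed. The reduction of small generations to independent excursions is the idea of \cite{K1}. Hyperbolicity is used to compare a path with the tree coded by its height in \cite{CM}. Our coding of the environment builds on \cite{Ca,CP,CF}, and homogenization relies on \cite{KV,DFGW}. The conductances of Model 2 are a variant of the ground state transform by $\sqrt g$ in the theory of optimal Hardy weights \cite{DFP,KPP}. We use the logarithmic mean, as in \cite{Maas}, because it makes $H$ harmonic.

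In Section \ref{s2} we state two propositions and deduce all our results from them. Section \ref{s3} proves the propositions.

\section{Proofs of the theorems and corollaries}\label{s2}

Positive constants $C,c_0$ may change from line to line and may depend on $a$. The Dirichlet form is $\cE(u)=\frac12\sum_{x,y}c(x,y)(u(x)-u(y))^2$, and $W$ is a standard Brownian motion.

\subsection{Two propositions}

The height is $K$-Lipschitz for a deterministic $K$. In Model 2 this follows from ellipticity and the superharmonicity of $g$. An \emph{environment} $\w$ is a $K$-Lipschitz function on $\Gamma$ vanishing at $o$, together with a conductance field in Model 2. Environments form a compact space $\Omega$. The environment seen from $x$ is
\[
\w_x(y)=H(xy)-H(x),
\]
together with the translated field. Similarly, put $(\theta_x\w)(y)=\w(xy)-\w(x)$. Replacing $H$ by $\w$ in the definition of $c$ gives a walk started from $o$, with law $P_\w$, and a total conductance $\pi(\w)$ at $o$. Under $\P_x$ the process $x^{-1}X$ has law $P_{\w_x}$, and $\pi(x)=e^{-vH(x)}\pi(\w_x)$.

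A \emph{phase} is a probability measure $\Pb$ on $\Omega$ under which $(\w,X_1)$ and $(\theta_{X_1}\w,X_1^{-1})$ have the same law and the chain $(\theta_{X_k}\w)$ is ergodic. Below, $F$ is either the inclusion $\Gamma\to\bG$, if $\Gamma$ is hyperbolic, or a bounded $Z$-harmonic map to $\R^m$ in Model 2. Its values lie in a compact space $\mathcal K$.

\begin{prop}\label{P1}
The following hold in both models.
\begin{enumerate}
\item[(a)] $\pi(\{r\le H<r+1\})\le C$ for all $r\ge0$.
\item[(b)] For every window $D$ and function $u$, $\sum_{x\in D}\pi(x)(u(x)-u(o))^2\le CwL\,\cE(u)$.
\item[(c)] There are distinct phases $\Pb_1,\dots,\Pb_p$, a labelling $\iota:\Gamma\to\{1,\dots,p\}$ and non-zero finite measures $\mu_j$ on $\mathcal K$ such that, for admissible windows,
\[
\frac1{w_n}\sum_{x\in D_n}\pi(x)\,\delta_{(F(x),\w_x,\iota(x))}\longrightarrow\sum_j\mu_j\otimes\Pb_j\otimes\delta_j .
\]
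If $F$ is the inclusion, the $\mu_j$ are as described in the introduction. In Model 2, $p=1$ and $\mu_1$ is a multiple, not depending on $F$, of the law of $\lim F(Z_k)$.
\item[(d)] There is $\sigma_j>0$ such that, as $R\to\infty$, the $P_\w$-law of $(\w(X_{\lfloor R^2t\rfloor})/R)_{t\ge0}$ converges in $\Pb_j$-probability to that of $\sigma_jW$. In Model 2, $\sigma_1^2=2\mathbf h/\bar c$.
\item[(e)] For every $\eta>0$, $\pi(\{x:H(x)\le R,\ \big||x|-\gamma H(x)\big|>\eta R\})=o(R)$.
\end{enumerate}
\end{prop}

Put $\pi_R=\pi/R$. For functions on $\Gamma$, write $f_R\approx f'_R$ if $f_R-f'_R$ tends to $0$ in $\pi_R$-measure on $\{H\le AR\}$ for every $A$, as $R\to\infty$. Let $\tau_\eps=\inf\{k:H(X_k)\le\eps R\}$.

\begin{prop}\label{P2}
Fix $\eps,T>0$. Let $\mathrm{dist}_R(x)$ be the Prokhorov distance between the $\P_x$-law of $(H(X_{\lfloor R^2t\rfloor\wedge\tau_\eps})/R)_{t\le T}$ and the law of $H(x)/R+\sigma_{\iota(x)}W$ stopped on entering $(-\infty,\eps]$. Then $\mathrm{dist}_R\approx0$, and
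\[
R^{-2}\,\E_x\big[\#\{k<\tau_\eps\wedge TR^2:\iota(X_k)\ne\iota(x)\}\big]\approx0 .
\]
\end{prop}

\subsection{Preliminary estimates}

This subsection uses Proposition \ref{P1} only. For $\lambda>0$, let $\ft$ be independent of the walk with $\P(\ft\ge k)=\alpha^k$, where $\alpha=e^{-\lambda/R^2}$. Put $u_R(x)=\P_x(T_o\le\ft)$. Constants may depend on $\lambda$.

\begin{lemm}\label{occ}
The walk is null recurrent. For fixed $\eps,T,A>0$ and large $R$,
\begin{gather}
\sum_{H(x)\le\eps R}\pi_R(x)(1-u_R(x))\le C\eps^{3/2},\label{low}\\
\P_o(X_\ft=x)=\frac{\pi_R(x)u_R(x)}{\sum_y\pi_R(y)u_R(y)}\le C\pi_R(x),\label{geom}\\
\sum_{k\le TR^2}\P_o(X_k=x)\le C_TR\,\pi(x),\qquad \P_o\Big(\max_{k\le TR^2}H(X_k)\ge AR\Big)\le\frac{C_T}A.\label{dom}
\end{gather}
\end{lemm}

\begin{proof}
By (a), the function $(1-H/R)_+$ has finite support and energy at most $C/R$. So the walk is recurrent, and an excursion from $o$ reaches height $R$ with probability at most $C/R$. By (c), $\pi$ is infinite.

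The function $u_R$ is the bounded solution of $u(o)=1$, $u(x)=\alpha\E_x[u(X_1)]$ for $x\neq o$. It therefore minimizes $\cE(u)+(\alpha^{-1}-1)\sum\pi u^2$ subject to $u(o)=1$. The same test function gives $\cE(u_R)\le C/R$. Now \eqref{low} follows from (a), (b) and the Cauchy--Schwarz inequality. By (c), $\pi_R(\{H\le\eps R\})\ge c_0\eps$ for large $R$. Taking $\eps$ small gives
\begin{equation}\label{mass}
\sum_{H(x)\le R}\pi_R(x)u_R(x)\ge c_0 .
\end{equation}
By reversibility, $\pi(o)\P_o(X_\ft=x)=\pi(x)u_R(x)\P_o(X_\ft=o)$. This proves \eqref{geom}, and hence the first bound in \eqref{dom}. In particular, the mean number of excursions started by time $TR^2$ is at most $C_TR$. The second bound follows.
\end{proof}

For a fixed $A_0$, put $Q_R=\sum_{H(x)\le A_0R}\pi_R(x)\P_x$. Its mass is bounded. By stationarity, it also satisfies the first bound in \eqref{dom}.

\begin{lemm}\label{average}
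Let $\Psi$ be continuous on $\Omega$, and let $\zeta$ be the exit time from $\{H\le AR\}$. Under $\P_o$ and under $Q_R$, in measure,
\[
R^{-2}\max_{k\le\zeta\wedge TR^2}\Big|\sum_{i<k}\big(\Psi(\w_{X_i})-\Eb_{\iota(X_i)}\Psi\big)\Big|\longrightarrow0 .
\]
\end{lemm}

\begin{proof}
Replacing $\Psi(\w_{X_i})$ by $M^{-1}\sum_{l<M}\Psi(\w_{X_{i+l}})$ changes each partial sum by $O(M)$. Define the continuous function
\[
\Phi_M(\w,j)=E_\w\Big|\frac1M\sum_{l<M}\Psi(\theta_{X_l}\w)-\Eb_j\Psi\Big| .
\]
By the Markov property and \eqref{dom}, the integral of the quantity in the lemma is at most
\[
O(M/R^2)+C_T\sum_{H(x)\le AR}\pi_R(x)\Phi_M(\w_x,\iota(x)).
\]
By (c), the upper limit is at most $C_TA\sum_j\Eb_j\Phi_M(\cdot,j)$. This tends to $0$ as $M\to\infty$, by the ergodic theorem.
\end{proof}

Put $\Psi_M(\w)=P_\w(X_k\ne o\text{ for }1\le k\le M)$ and $\rho_j=\lim_M\Eb_j\Psi_M$. The next lemma replaces the explicit hitting probabilities available on trees.

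\begin{lemm}\label{escape}
We have $\rho_j>0$ and, for admissible windows,
\begin{equation}\label{late}
\lim_{M\to\infty}\limsup_{n\to\infty}\frac1{w_n}\sum_{x\in D_n}\pi(x)\P_x(M<T_x^+<T_o)=0 .
\end{equation}
\end{lemm}

\begin{proof}
Let $N_r(x,y)$ be the mean number of visits to $y$, starting from $x$, before leaving $V_r=\{H>r\}\setminus\{o\}$. We first show that
\begin{equation}\label{slab}
N_{H(z)-1}(z,z)\le C\qquad(z\ne o).
\end{equation}
In Model 1, the first step goes down with probability at least $1/\#S$, which suffices.

In Model 2 we may ignore the finitely many $z$ with $H(z)\le1$. Since
\begin{equation}\label{current}
c(x,y)(H(y)-H(x))=a(x,y)(g(x)-g(y)),
\end{equation}
$H(X_k)$ is a martingale until $T_o$. So the walk leaves the finite slab $\{|H-H(z)|<1\}$ downwards with probability at least $1/(K+2)$. All edges meeting the slab have conductance at least $c_0\pi(z)$. By Rayleigh's principle and the transience of the Cayley graph, the mean number of visits to $z$ before leaving the slab is bounded. Decomposing at the last such visit, we see that the walk leaves downwards without returning to $z$ with probability at least $c_0$. This proves \eqref{slab}.

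Now start from $x\neq o$, and let $\zeta_i$ be the exit time from $V_{H(x)-i}$. Suppose that $X_{\zeta_i}=z$ belongs to $V_r$, where $r=H(x)-i-1$. Then $V_r\subset V_{H(z)-1}$, and the mean number of visits to $x$ during $[\zeta_i,\zeta_{i+1})$ is
\[
N_r(z,x)=\frac{\pi(x)}{\pi(z)}N_r(x,z)\le Ce^{-vi}N_r(z,z)\le Ce^{-vi}.
\]
If $z\notin V_r$, this time interval is empty. Summing over $i$ gives $\P_x(T_o<T_x^+)\ge c_0$. Hence $\Psi_M(\w_x)\ge c_0$ when $|x|>M$, and $\rho_j\ge c_0$ by (c). We also obtain, for each $i$,
\[
\P_x(M<T_x^+<T_o)\le P_{\w_x}\Big(\min_{k\le M}\w_x(X_k)\ge-i\Big)+Ce^{-vi}.
\]
The first term is an upper semicontinuous function of $\w_x$. By (d), its $\Pb_j$-mean tends to $0$ as $M\to\infty$. Apply (c), and let $M$ and then $i$ tend to infinity.
\end{proof}

\subsection{Proofs of Theorem \ref{Tsmall}, Corollary \ref{Csmall} and Theorem \ref{Tgen}(iii)}

Let $f$ be continuous on $\mathcal K$ with $|f|\le1$. Let $S_i$ be the sum of $f(F(x))$ over the distinct vertices of $D_n$ visited during the $i$-th excursion from $o$. The $S_i$ are i.i.d. By reversibility, an excursion visits $x$ with probability
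\[
q_x=\frac{\pi(x)}{\pi(o)}\,\P_x(T_o<T_x^+).
\]
Vertices seen in several excursions are negligible, since by (a) and \eqref{small}
\[
\E_o\Big|\sum_{i\le n}S_i-\sum_{x\in\cD_n}f(F(x))\Big|\le\sum_{x\in D_n}(nq_x)^2\le Cne^{-v\ell_n}\,nw_n=o(nw_n).
\]
If $|x|>M$, then $\P_x(T_o<T_x^+)=\Psi_M(\w_x)-\P_x(M<T_x^+<T_o)$. So (c) and \eqref{late} give
\[
\frac{\E_oS_1}{w_n}\longrightarrow\frac1{\pi(o)}\sum_j\rho_j\int f\,d\mu_j .
\]

For the variance, let $U(x)$ be the mean time spent in $D_n$ before $T_o$, starting from $x$. Bounding $|S_1|$ by the time spent in $D_n$ gives $\E_oS_1^2\le2\pi(o)^{-1}\sum_{D_n}\pi U$. Kill the walk also outside a large finite set. For the corresponding function, $U(o)=0$ and $\cE(U)=\sum_{D_n}\pi U$. By (a) and (b),
\[
\Big(\sum_{D_n}\pi U\Big)^2\le Cw_n\sum_{D_n}\pi U^2\le Cw_n^2L_n\sum_{D_n}\pi U .
\]
Removing the killing by monotone convergence, we get $\E_oS_1^2\le Cw_n^2L_n$. The variance of $(nw_n)^{-1}\sum_{i\le n}S_i$ is thus at most $CL_n/n$, which tends to $0$.

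We have shown that $(nw_n)^{-1}\sum_{x\in\cD_n}\delta_{F(x)}$ converges in probability to $\pi(o)^{-1}\sum_j\rho_j\mu_j$. This is Theorem \ref{Tgen}(iii). Theorem \ref{Tsmall} follows by taking $k$-fold products, since tuples with a repetition are negligible. Dividing by the case $f=1$ gives the convergence in Corollary \ref{Csmall}. The limit points are distinct because $\widehat\mu$ has no atoms, so the Gromov products are tight.\qed

\subsection{The height process and the volume of the range}

In this subsection, $F$ is the inclusion if $\Gamma$ is hyperbolic and is constant otherwise. Put
\[
Y^R(x)=\big(H(x)/R,\,F(x),\,\iota(x)\big)\in\mathcal Y:=[0,\infty)\times\mathcal K\times\{1,\dots,p\}.
\]
By (c), applied to the windows $\{H\le\lfloor rR\rfloor\}$, the image of $\pi_R$ under $Y^R$ converges vaguely to $\mathbf m=dr\otimes\sum_j\mu_j\otimes\delta_j$. The limit process will be $Y_t=(\sigma_{J_t}B_t,\xi_t,J_t)$, with marks in $\mathcal K\times\{1,\dots,p\}$.

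\begin{lemm}\label{tight}
Under $\P_o$, the processes $H(X_{\lfloor R^2t\rfloor})/R$ are tight, with continuous limits.
\end{lemm}

\begin{proof}
We use the forward-backward decomposition of \cite{LZ}. Let $f=H\wedge AR$, let $P$ be the transition operator, and put $M_i^\pm=f(X_{i\pm1})-Pf(X_i)$. Then $f(X_{i+1})-f(X_{i-1})=M_i^+-M_i^-$.

Under the reversible measure $\P_\pi=\sum_x\pi(x)\P_x$, the $M_i^+$ are martingale differences, and so are the $M_i^-$ in reversed time. They are bounded and vanish if $H(X_i)>AR+K$. Burkholder's inequality and (a) give
\[
\E_\pi\max_{k\le m}\Big|\sum_{i=1}^kM_i^\pm\Big|^4\le Cm^2AR .
\]
Let $E_T$ be the event that $f(X)$ oscillates by more than $\eta R$ over some interval of length $sR^2$ in $[0,TR^2]$. Covering by $O(T/s)$ intervals of length $2sR^2$, we get $\P_\pi(E_T)\le C_TAsR/\eta^4$ for large $R$.

By \eqref{mass}, there is $T_0$ with $\P_\pi(T_o\le T_0R^2)\ge c_0R$. The strong Markov property gives $c_0R\,\P_o(E_T)\le\P_\pi(E_{T+T_0})$. So $\P_o(E_T)\le C_TAs/\eta^4$, and \eqref{dom} removes the truncation.
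\end{proof}

Let $\mathbf e$ be an independent exponential time of rate $\lambda$. For $f$ bounded and continuous on $\mathcal Y$, define
\[
K^0_\lambda f(r,\xi,j)=\E\big[f(r+\sigma_jW_{\mathbf e},\xi,j)\,;\ r+\sigma_jW_t>0\text{ for all }t\le\mathbf e\big].
\]

\begin{lemm}\label{killed}
We have $\E_x[f(Y^R(X_\ft));\ft<T_o]\approx K_\lambda^0f(Y^R(x))$.
\end{lemm}

\begin{proof}
On a hyperbolic group, iterating \eqref{hyp} shows that every nearest-neighbour path $x_0,\dots,x_m$ with $1\le m\le n$ satisfies, for all $w$,
\begin{equation}\label{chain}
(x_0|x_m)_w\ge\min_{i<m}d(w,x_i)-\Delta_n,\qquad\Delta_n=\delta\lceil\log_2n\rceil+1 .
\end{equation}
Since $|x|\ge H(x)/K$, the point $F(X_k)$ moves by $o(1)$ before time $\tau_\eps\wedge TR^2$. Proposition \ref{P2} therefore gives the lemma with $\tau_\eps$ in place of $T_o$, and Brownian motion killed at $\eps$ in place of $0$. It remains to show that a walk which comes low soon hits $o$:
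\begin{equation}\label{hit}
\lim_{\eps\to0}\limsup_{R\to\infty}Q_R(\tau_\eps\le\ft<T_o)=0 .
\end{equation}

Let $\Theta=R^{-2}\#\{k<\tau_\eps:H(X_k)\le2\eps R\}$. Applying the Markov property at time $k$ and then reversing the path before $k$, we find
\begin{align*}
Q_R[\Theta\,;\tau_\eps\le\ft<T_o]
&\le R^{-2}\sum_k\alpha^k\,Q_R\big[1-u_R(X_k)\,;\,k<\tau_\eps,\ H(X_k)\le2\eps R\big]\\
&\le C\sum_{H(y)\le2\eps R}\pi_R(y)\,(1-u_R(y))\,\P_y(\ft<\tau_\eps).
\end{align*}
By Proposition \ref{P2}, the last factor is at most $C\eps$ outside a set of $\pi_R$-measure $o(1)$. By \eqref{low}, the upper limit of the sum is at most $C\eps^{5/2}$.

On the other hand, a Brownian motion started above $2\eps$ spends time $\eps^2\Theta_0$ in $(\eps,2\eps)$ before hitting $\eps$, where $\Theta_0>0$ has a fixed law. Starting points below height $2\eps R$ have mass $O(\eps)$. So Proposition \ref{P2} and Markov's inequality give, for every $\eta>0$,
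\[
\limsup_RQ_R(\tau_\eps\le\ft<T_o)\le C\eps+C\,\P(\Theta_0\le C\eta)+\frac{C\eps^{5/2}}{\eta\eps^2}.
\]
Letting $\eps$ and then $\eta$ tend to $0$ proves \eqref{hit}.
\end{proof}

\begin{lemm}\label{walsh}
Under $\P_o$, on bounded time intervals, the process $H(X_{\lfloor R^2t\rfloor})/R$ and the measure $R^{-2}\sum_k\delta_{(k/R^2,Y^R(X_k))}$ converge jointly in law to $\sigma_{J_t}B_t$ and $dt\,\delta_{Y_t}$.
\end{lemm}

\begin{proof}
Put $u(r,\xi,j)=\exp(-r\sqrt{2\lambda}/\sigma_j)$. The variable $B_{\mathbf e}$ is exponential with rate $\sqrt{2\lambda}$, and the mark at time $\mathbf e$ is independent of it. Thus $Y_{\mathbf e}$ has law proportional to $u\,\mathbf m$. From a general starting point, the kernel of the Markov process $Y$ at time $\mathbf e$ is therefore
\[
K_\lambda f=K^0_\lambda f+u\,\frac{\int fu\,d\mathbf m}{\int u\,d\mathbf m}.
\]
It preserves bounded continuous functions. For the walk, put $K^R_\lambda\varphi(x)=\E_x\varphi(X_\ft)$, so that
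\[
K^R_\lambda\varphi(x)=\E_x[\varphi(X_\ft);\ft<T_o]+u_R(x)K_\lambda^R\varphi(o).
\]
We claim that if the $\varphi_R$ are uniformly bounded and $\varphi_R\approx f\circ Y^R$, then
\begin{equation}\label{resolvent}
K^R_\lambda\varphi_R(o)\to\frac{\int fu\,d\mathbf m}{\int u\,d\mathbf m},\qquad K^R_\lambda\varphi_R\approx(K_\lambda f)\circ Y^R .
\end{equation}
Lemma \ref{killed} with $f=1$ gives $u_R\approx u\circ Y^R$. The first assertion then follows from \eqref{geom}, since $H(X_\ft)/R$ is tight under $\P_o$.

For the second, we only need to replace $\varphi_R$ by $f\circ Y^R$ in the killed term. On $\{H(X_\ft)\le AR\}$, stationarity bounds the $Q_R$-integral of the error by $\sum_{H\le AR}\pi_R|\varphi_R-f\circ Y^R|$, which tends to $0$. By Lemma \ref{killed}, the event $\{H(X_\ft)>AR,\ \ft<T_o\}$ has asymptotically small $Q_R$-measure when $A$ is large. This proves \eqref{resolvent}.

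Now take bounded continuous $f_1,\dots,f_m$ and positive $\lambda_1,\dots,\lambda_m$. Up to $o(1)$, the expectation of
\[
\prod_{i=1}^m\Big(R^{-2}\sum_ke^{-\lambda_ik/R^2}f_i(Y^R(X_k))\Big)
\]
is the sum, over the orderings of the indices, of terms
\[
(\Lambda_1\cdots\Lambda_m)^{-1}K^R_{\Lambda_1}\big(f_1K^R_{\Lambda_2}(f_2\cdots K^R_{\Lambda_m}f_m)\big)(o),\qquad\Lambda_i=\lambda_i+\dots+\lambda_m,
\]
where $f_i$ stands for $f_i\circ Y^R$. By repeated use of \eqref{resolvent}, these converge to the same expressions for $Y$. The variables in the product are bounded, so they converge jointly in law. With Lemma \ref{tight}, this gives the convergence of the measures. A continuous height process is determined by the limiting measure, so the convergence is joint.
\end{proof}

\begin{lemm}\label{volume}
In $\P_o$-probability, $n^{-1}\max_{k\le n}\big|\#\cR_k-\sum_{i<k}\rho_{\iota(X_i)}\big|\to0$.
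\end{lemm}

\begin{proof}
Take $R=\sqrt n$. Let $I_i$ be the indicator of $X_i\notin\{X_{i+1},\dots,X_{i+M}\}$. Counting each vertex at its last visit gives
\[
\max_{k\le n}\Big|\#\cR_k-\sum_{i<k}I_i\Big|\le M+1+\mathcal N,
\]
where $\mathcal N$ counts the $i\le n$ for which the next return to $X_i$ takes more than $M$ and at most $n$ steps.

By \eqref{dom}, we may discard paths exceeding height $AR$, at a cost $C/A$ in probability. The mean number of times with $H(X_i)\le\eps R$ is at most $C\eps n$. For $H(x)>\eps R$, again by \eqref{dom},
\[
\P_x(M<T_x^+\le n)\le\P_x(M<T_x^+<T_o)+CRe^{-v\eps R}.
\]
So \eqref{dom} and \eqref{late} show that $\mathcal N/n\to0$ in probability, as $n\to\infty$ and then $M\to\infty$.

The sum $\sum_{i<k}(I_i-\Psi_M(\w_{X_i}))$ splits, according to $i$ modulo $M$, into $M$ martingales with bounded increments. It is therefore $o(n)$ in probability, uniformly in $k\le n$. Apply Lemma \ref{average} to $\Psi_M$ and let $M\to\infty$.
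\end{proof}

In Model 2 there is one phase, so Lemmas \ref{walsh} and \ref{volume} prove Theorem \ref{Tgen}(i) and (ii).

\subsection{Proofs of Theorem \ref{Tcrit} and Corollary \ref{Ccrit}}

Let $\Gamma$ be hyperbolic. For all $x,y$,
\begin{equation}\label{ancona}
H(y)-H(x)\ge c_0\,d(x,y)-C\,(o|y)_x-C .
\end{equation}
In Model 1 this follows from $|y|-|x|=d(x,y)-2(o|y)_x$. In Model 2 we use Ancona's theorem \cite{An}, \cite[Section 27]{Wo}. It applies to uniformly elliptic nearest-neighbour walks with spectral radius less than $1$ on hyperbolic graphs of bounded degree. It states that the Martin boundary is the Gromov boundary, and that the Green function satisfies $G(o,y)\le CG(o,x')G(x',y)$ for $x'$ on a geodesic from $o$ to $y$. Choose $x'$ within distance $(o|y)_x+\delta$ of $x$. Since $G(x',y)$ decays exponentially in $d(x',y)$, we get \eqref{ancona}.

\begin{proof}[Proof of \eqref{treeapprox}]
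Write $\Delta=\Delta_n$. Let $k\le l\le n$, and let $m\in[k,l]$ minimize $|X_m|$. By \eqref{chain},
\begin{equation}\label{three}
(X_k|X_l),\ (X_k|X_m),\ (X_m|X_l)\ \ge\ |X_m|-\Delta .
\end{equation}
This gives one of the two inequalities.

For the other, suppose that $(X_k|X_l)\ge|X_m|+N$, where $N=C_1\Delta$ and $C_1$ is a large integer. We show that the walk must climb back to an old branch. Fix in advance a geodesic from $o$ to each vertex. Let $y$ be the vertex of the geodesic to $X_k$ with $|y|=|X_m|+N$. By \eqref{hyp}, $(y|X_l)\ge|y|-\delta$, that is, $(o|X_l)_y\le\delta$. Also $(o|X_m)_y\ge N>2\delta$. Hence \eqref{hyp}, based at $y$, gives $(X_m|X_l)_y\le2\delta$. By \eqref{chain},
\begin{equation}\label{back}
d(X_i,y)\le\Delta+2\delta\qquad\text{for some }i\in[m,l].
\end{equation}
Moreover, \eqref{hyp} and \eqref{three} give $(y|X_m)\ge|X_m|-\Delta-\delta$, that is, $(o|y)_{X_m}\le\Delta+\delta$. By \eqref{ancona},
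\begin{equation}\label{high}
H(y)\ge H(X_m)+c_0N-C\Delta .
\end{equation}

Now fix deterministic times $k\le m\le i\le n$. The vertex $y$, when it exists, is a function of $X_k$ and $X_m$. By reversibility, the probability of going from $x$ to $z$ in a given number of steps is at most $\pi(z)/\pi(x)$. The ball in \eqref{back} has at most $e^{C\Delta}$ vertices. On the event \eqref{high}, the conditional probability that $X_i$ lies in this ball, given the path up to time $m$, is thus at most $e^{C\Delta-c_0N}$. This is at most $n^{-5}$ if $C_1$ is large. Sum over $k,m,i$ and apply the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of (i)--(iii)]
Take $R=\sqrt n$ in Lemma \ref{walsh}. By \eqref{ancona} and \eqref{three},
\[
d(X_k,X_l)\le C\max_{k\le i,i'\le l}|H(X_i)-H(X_{i'})|+C\Delta_n .
\]
So $|X_{\lfloor nt\rfloor}|/\sqrt n$ is tight with continuous limits. By (e) and \eqref{dom}, its difference with $\gamma H(X_{\lfloor nt\rfloor})/\sqrt n$ tends to $0$ in $dt\otimes\P_o$-measure. This proves (i).

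Lemmas \ref{walsh} and \ref{volume} give the joint uniform convergence of $\#\cR_{\lfloor nt\rfloor}/n$ to $\int_0^t\rho_{J_s}ds$. Realize these convergences almost surely by Skorokhod's theorem. On a compact time interval where $h>0$, the positions of the walk have diameter $o(1)$ in $\bG$, by \eqref{chain}. Lemma \ref{walsh} identifies their limit as the mark $\xi_t$ of that interval. Finitely many such intervals cover all but an arbitrarily small part of $[0,1]$. This proves (ii).

By (i) and \eqref{treeapprox}, $d(X_{\lfloor ns\rfloor},X_{\lfloor nt\rfloor})/\sqrt n$ converges uniformly to $d_h(s,t)$. So the correspondence pairing $X_{\lfloor nt\rfloor}$ with the class of $t$ has vanishing distortion. The measure on $\cR_n$ is the image of $n^{-1}\sum_{x\in\cR_n}\delta_{T_x/n}$, which converges to $\rho_{J_t}dt$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Ccrit}]
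By (ii), the pairs $(T_{\cX_i}/n,\cX_i)$ converge to $(U_i,\xi_{U_i})$, jointly with the height. Then (i) and \eqref{treeapprox} give the limit of the Gromov products.

If $U_1$ and $U_2$ lie in the same excursion, the minimum of $h$ between them is positive. Otherwise $\xi_{U_1}\ne\xi_{U_2}$ almost surely, and the Gromov product is tight. This excludes intermediate scales.

If $p=1$, the $U_i$ are uniform, and so is the ratio of the smaller to the larger. By the arcsine law, they lie in the same excursion with probability $\int_0^1\frac2\pi\arcsin\sqrt s\,ds=\frac12$.
\end{proof}

\section{Proofs of Propositions \ref{P1} and \ref{P2}}\label{s3}

One observation is common to both models. Let $\varphi$ be continuous on $\Omega\times S$. By (a) and the symmetry of $c$,
\begin{equation}\label{rev}
\sum_{x\in D}\sum_{s\in S}c(x,xs)\big(\varphi(\w_x,s)-\varphi(\theta_s\w_x,s^{-1})\big)=O(1),
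\end{equation}
since only edges leaving the window contribute. So every limit of $w_n^{-1}\sum_{D_n}\pi(x)\delta_{\w_x}$ with $w_n\to\infty$ is reversible, in the sense required of a phase.

\subsection{The Green metric}\label{sgreen}

Let $p_k$ be the transition probabilities of $Z$, let $G(x,y)=\sum_kp_k(x,y)/a(y)$, and let $\cE_a$ be its Dirichlet form. Thus $g=G(\cdot,o)/G(o,o)$. By non-amenability and ellipticity, there is $\beta<1$ with $p_k(x,y)\le C\beta^k$. Moreover $g\in\ell^2$, and $\|u\|_2^2\le C\cE_a(u)$ on $\ell^2$.

\begin{proof}[Proof of (a)]
For $t\le1$, we have $\cE_a(g\wedge t)\le\cE_a(g\wedge t,g)=t/G(o,o)$. Hence $\#\{g\ge t\}\le C/t$, which gives (a). We also obtain, for all $y$,
\begin{equation}\label{tail}
\P_y(H(Z_k)\le L)\le Ce^L\beta^k .\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of (b)]
Since $w\ge L/2$, it suffices to treat $D=\{H\le L\}$. By the Cauchy--Schwarz inequality,
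\[
(u(Z_k)-u(o))^2\le k\sum_{i<k}(u(Z_{i+1})-u(Z_i))^2 .
\]
Multiply by the indicator of $H(Z_k)\le L$, take expectations and sum over $k$. The left side becomes comparable to the sum in (b). On the right side, the coefficient of $(u(y)-u(x))^2$, for neighbours $x,y$, is at most
\begin{equation}\label{coef}
\sum_{i,l\ge0}(i+l+1)\,p_i(o,x)\,\P_y(H(Z_l)\le L).
\end{equation}
We have $\sum_ip_i(o,x)\le Cg(x)$. Splitting at $i=C(1+H(x))$ gives
\[
\sum_iip_i(o,x)\le C(1+H(x))g(x).
\]
Since $g(Z)$ is a supermartingale, $Z$ reaches $\{H\le L\}$ from $y$ with probability at most $e^{L-H(y)}$. Together with \eqref{tail}, this gives
\[
\sum_l\P_y(H(Z_l)\le L)\le CL\min(1,e^{L-H(y)}),\qquad\sum_l(l+1)\P_y(H(Z_l)\le L)\le CL^2 .
\]
So \eqref{coef} is at most $CL^2g(x)\le CL^2c(x,y)$.
\end{proof}

\begin{proof}[Proof of (c) and (e)]
Bias the law of $a$ by $a(o)$, and extend $Z$ to negative times by an independent walk from $o$. The shift $\vartheta$, which advances time by one and recentres at $Z_1$, preserves this law and is ergodic. For $i\ge0$, let $\w^{(i)}$ be the environment made of the field $a$ and the function
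\[
y\mapsto-\log\frac{G(Z_{-i},y)}{G(Z_{-i},o)} .
\]
A transient chain converges to its Martin boundary \cite[Section 24]{Wo}. So $\w^{(i)}$ converges almost surely to some $\w^{(\infty)}$. Also,
\[
\w_{Z_k}=\w^{(k)}\circ\vartheta^k,\qquad\w^{(\infty)}\circ\vartheta=\theta_{Z_1}\w^{(\infty)} .
\]
Maker's theorem \cite{Mak} states that if uniformly bounded variables $f_k$ converge almost surely to $f$, then $n^{-1}\sum_{k<n}f_k\circ\vartheta^k\to\E f$ almost surely. So the empirical law of $(\w_{Z_k})$ converges to the law of $\w^{(\infty)}$. In particular $\bar c$ exists. Applied to the increments of $H(Z_k)$, the theorem gives $H(Z_k)/k\to\mathbf h$, and $\mathbf h>0$ by \eqref{tail}.

The sequence $F(Z_k)$ converges almost surely. If $F$ is harmonic, it is a bounded martingale. If $F$ is the inclusion, $(Z_k|Z_{k+1})$ grows linearly, so the sequence is Cauchy for a visual metric.

For any function $\varphi$,
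\[
\sum_{x\in D_n}\pi(x)\varphi(x)=\frac1{G(o,o)}\,\E_o\Big[\sum_{k:Z_k\in D_n}\frac{\pi(\w_{Z_k})}{a(Z_k)}\,\varphi(Z_k)\Big].
\]
Up to $o(L_n)$ exceptions, the times in this sum are those of $[\ell_n/\mathbf h,L_n/\mathbf h]$. By \eqref{tail}, times beyond $CL_n$ contribute $o(1)$ in mean. Bounded convergence now gives the limit in (c). Here $\Pb_1$ is the law of $\w^{(\infty)}$ biased by $\pi(\w)/a(o)$, and $\mu_1$ is $\bar c/(\mathbf hG(o,o))$ times the law of $\lim F(Z_k)$. By Kingman's theorem, $|Z_k|/k$ converges to a constant, so the same computation gives (e).

The measure $\Pb_1$ is reversible by \eqref{rev}. A bounded invariant function $\varphi$ therefore satisfies $\varphi(\theta_s\w)=\varphi(\w)$ almost everywhere, for all $s\in S$. Then $\varphi(\w^{(\infty)})$ is $\vartheta$-invariant, hence constant. So $\Pb_1$ is a phase.

Finally, suppose that $\Gamma$ is hyperbolic and that harmonic measure has an atom $\xi$. The Martin kernel at $\xi$ would equal $\P_x(Z_\infty=\xi)/\P_o(Z_\infty=\xi)$, and would be bounded. But Ancona's inequality shows that it is at least $c_0/g(x)$ along a ray from $o$ to $\xi$. So there are no atoms.
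\end{proof}

\begin{proof}[Proof of (d)]
The drift $E_\w[\w(X_1)]$ is continuous in $\w$. By \eqref{current}, it vanishes at $\w_x$ for $x\ne o$. So $\w(X_k)$ is a martingale for $\Pb_1$-almost every $\w$. The ergodic theorem and the martingale invariance principle give (d), with $\sigma_1^2=\Eb_1\Sigma$ and $\Sigma(\w)=E_\w[\w(X_1)^2]$.

By \eqref{current}, the sum of $c(x,y)|H(y)-H(x)|$ over the edges leaving $\{H\le r\}$ equals $1/G(o,o)$ for every $r\ge0$. Integrating over $r\in[0,L]$ gives
\[
\sum_{H(x)\le L}\pi(x)\Sigma(\w_x)=\frac{2L}{G(o,o)}+O(1).
\]
Comparing with (c) yields $\sigma_1^2=2\mathbf h/\bar c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2} in Model 2]
There is only one label. Let $M$ be the martingale part of $H(X)-H(X_0)$. The two processes agree until $T_o$, and $H(X_k)\le H(X_0)+2\max_{i\le k}|M_i|+K$. The increments of $M$ are bounded, so $\max_{k\le TR^2}H(X_k)/R$ is tight under $Q_R$.

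The conditional variance of an increment is a continuous function of $\w_{X_k}$, with $\Pb_1$-mean $\sigma_1^2$. By Lemma \ref{average}, $R^{-2}\langle M\rangle_{\lfloor R^2t\rfloor}\to\sigma_1^2t$ uniformly on $[0,T]$, in $Q_R$-measure. This convergence therefore holds in $\P_x$-probability, uniformly outside a set of starting points of $\pi_R$-measure $o(1)$. Apply the martingale invariance principle and stop at level $\eps$.
\end{proof}

\subsection{The word metric}\label{sword}

Coornaert \cite{Co} proved that $C^{-1}b^k\le\#\Gamma_k\le Cb^k$ in every non-elementary hyperbolic group. This gives (a), and (e) is trivial.

Order $S$. The \emph{parent} of $x\ne o$ is $x^*=xs$, where $s$ is the first generator with $|xs|<|x|$. This defines a spanning tree whose branches are geodesics. We use it for counting only; the walk moves on the whole Cayley graph.

\begin{proof}[Proof of (b)]
For $x\in\Gamma_k$, $(u(x)-u(o))^2$ is at most $k$ times the sum of $(u(z)-u(z^*))^2$ over the ancestors $z\ne o$ of $x$, including $x$. A vertex $z$ has at most $Cb^{k-|z|}$ descendants in $\Gamma_k$. Hence $\sum_{\Gamma_k}\pi(u-u(o))^2\le Ck\,\cE(u)$. Sum over $k$.
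\end{proof}

\subsubsection{Coding the environment}

If $(o|w)_x\le r$, a geodesic from $o$ to $w$ passes within distance $r+\delta$ of $x$. Therefore
\begin{equation}\label{minplus}
|w|-|x|=\min_{|z|\le r+\delta}\big(\w_x(z)+d(xz,w)\big).
\end{equation}
The \emph{type} of $x$ consists of the set of $y$ such that $xy$ is $x$ or a descendant of $x$, together with the restrictions of these $\w_{xy}$ to the ball of radius $2\delta$.

There are finitely many types, by Cannon's argument \cite{Ca}. Indeed, if $w$ is within distance $2\delta+1$ of such a vertex $xy$, then $(o|w)_x\le2\delta+1$. By \eqref{minplus} and induction on $|y|$, the restriction of $\w_x$ to the ball of radius $3\delta+1$ determines the type.

The type of $x$ determines the generators leading to its children, and their types. We thus obtain a finite directed graph on the types, with edges labelled by generators and adjacency matrix $\mathsf A$. Each $x\in\Gamma_k$ is coded by a unique path of length $k$ starting from the type of $o$.

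\begin{lemm}\label{couple}
Suppose that the codes of $x$ and $\tilde x$ have the same last $N$ edges. Then $\w_x=\w_{\tilde x}$ on the ball of radius $N$. They also agree along every nearest-neighbour path $o=y_0,\dots,y_m$ with $m\le n$ and $\w_x(y_i)\ge-N+\Delta_n$ for all $i<m$.
\end{lemm}

\begin{proof}
Let $x'$ be the ancestor of $x$ at distance $N$. If $(x|xy)\ge|x|-N$, then \eqref{hyp} gives $(o|xy)_{x'}\le\delta$. By \eqref{minplus} at $x'$, $\w_x(y)$ is then a function of $y$ and the last $N$ edges.

If $|y|\le N$, this condition holds for both $x$ and $\tilde x$. For a path, argue by induction on $m$. If the two functions agree at $y_0,\dots,y_{m-1}$, then \eqref{chain} shows that the condition holds at $y_m$ for both $x$ and $\tilde x$.
\end{proof}

Each left-infinite path $\fp$ in the graph of types thus defines an environment $\w_\fp$, the limit of $\w_x$ as the code of $x$ shares longer and longer endings with $\fp$. The map $\fp\mapsto\w_\fp$ is continuous, and Lemma \ref{couple} holds with $\w_\fp$ in place of $\w_{\tilde x}$. Let $\vartheta$ delete the last edge of $\fp$. If that edge has label $s^{-1}$, then
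\begin{equation}\label{parent}
\w_{\vartheta\fp}=\theta_s\w_\fp,\qquad\w_\fp(s)=-1 .
\end{equation}

\subsubsection{The phases}

By Coornaert's bound, $\mathsf A$ has spectral radius $b$ and the powers of $\mathsf A/b$ are bounded. Call a strongly connected component \emph{maximal} if its spectral radius is $b$, and denote these components by $\mathcal C_i$. As in \cite{CF}, boundedness implies that none is accessible from another.

We use the following consequences of the Perron--Frobenius theorem. For each $i$ there are non-negative left and right eigenvectors $l_i,r_i$ for the eigenvalue $b$, positive on $\mathcal C_i$. The vector $l_i$ is supported on the types accessible from $\mathcal C_i$, and $r_i$ on the types leading to $\mathcal C_i$. Normalize them by $\sum_\fa l_i(\fa)=l_i\cdot r_i=1$. Let $\mathfrak d$ be the least common multiple of the periods of the $\mathcal C_i$. Then
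\begin{equation}\label{PF}
\frac1{\mathfrak d}\sum_{l=k}^{k+\mathfrak d-1}b^{-l}\mathsf A^l(\fa,\fa')\underset{k\to\infty}\longrightarrow\sum_ir_i(\fa)l_i(\fa').
\end{equation}
A type outside the maximal components either follows none of them or precedes none of them. So there is $\beta<1$ such that, for $k'\le k$,
\begin{equation}\label{outside}
\#\Big\{x\in\Gamma_k:\text{its ancestor in }\Gamma_{k'}\text{ has type outside }\bigcup_i\mathcal C_i\Big\}\le Cb^k(\beta^{k'}+\beta^{k-k'}).
\end{equation}

Define two measures for each $i$.
\begin{itemize}
\item Give the rays of the spanning tree through $x$ the mass $b^{-|x|}r_i(\text{type of }x)$. Let $\nu_i\neq0$ be the image measure on $\partial\Gamma$. It has no atoms, because the rays with a given endpoint meet each sphere in a bounded number of vertices.
\item Give the left-infinite paths ending with a specified path of length $N$ from $\fa$ the mass $l_i(\fa)b^{-N}$. This defines a probability measure $m_i$. We use the same name for its image on $\Omega$.
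\end{itemize}
The types strictly after $\mathcal C_i$ form a block of spectral radius less than $b$. So $m_i$-almost every path lies in $\mathcal C_i$ except for finitely many final edges. At most $Cb^k$ paths of length $k$ leave any type, so
\begin{equation}\label{shift}
(\vartheta^k)_*m_i\le Cm_i\qquad\text{for all }k .
\end{equation}

\begin{proof}[Proof of (c)]
Let $i(x)$ be the index of the maximal component met by the code of $x$, chosen arbitrarily if there is none. Count codes with a specified beginning and a specified ending by means of \eqref{PF}. A long beginning nearly determines the position in $\bG$. A long ending nearly determines $\w_x$, and determines $i(x)$ outside a set of small mass, by \eqref{outside}. Thus, for admissible windows,
\begin{equation}\label{joint}
\frac1{w_n}\sum_{x\in D_n}b^{-|x|}\delta_{(x,\w_x,i(x))}\longrightarrow\sum_i\nu_i\otimes m_i\otimes\delta_i .
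\end{equation}
In particular $\nu=\sum_i\nu_i$.

Let $f\ge0$ be continuous on $\bG$. Since $f(xs)-f(x)\to0$ as $|x|\to\infty$, inserting $f(x)$ in \eqref{rev} gives a sum which is $o(w_n)$ when $w_n\to\infty$. Hence the measure
\[
M_f=\sum_i\nu_i(f)\,\pi(\w)\,m_i(d\w)
\]
is reversible.

Let $\varphi$ be a bounded invariant function for $M_1$. By \eqref{parent}, $\varphi(\w_\fp)$ is $\vartheta$-invariant $m_i$-almost everywhere. On paths lying entirely in $\mathcal C_i$, the measure $m_i$ is equivalent to the law of a stationary irreducible finite Markov chain, the Parry measure. So $\varphi(\w_\fp)$ is almost everywhere constant there. Almost every other path enters this set after finitely many deletions. By \eqref{shift}, $\varphi$ is constant $m_i$-almost everywhere.

It follows that $M_1$ has finitely many ergodic components, which we normalize as phases $\Pb_1,\dots,\Pb_p$. Each $m_i$ satisfies $m_i\le C\Pb_j$ for exactly one $j=j(i)$. Put $\iota(x)=j(i(x))$. The part of $M_f$ coming from $\{i:j(i)=j\}$ is invariant and absolutely continuous with respect to $\Pb_j$. It therefore equals $\mu_j(f)\Pb_j$ for some number $\mu_j(f)$. Integrating $1/\pi(\w)$ gives
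\[
\Eb_j[1/\pi(\w)]\;\mu_j=\sum_{i:j(i)=j}\nu_i .
\]
Multiplying \eqref{joint} by $\pi(\w_x)$ now proves (c).
\end{proof}

\begin{proof}[Proof of (d)]
The process $\w(X_k)$ is an antisymmetric additive functional, with bounded increments, of a reversible ergodic chain. The theorem of Kipnis and Varadhan, in the form given in \cite{DFGW}, gives the convergence in (d), with
\[
\sigma_j^2=\inf_{\chi\in L^2(\Pb_j)}\Eb_jE_\w\big[\psi_\chi(\w,X_1)^2\big],\qquad\psi_\chi(\w,s)=\w(s)+\chi(\theta_s\w)-\chi(\w).
\]
We show that the infimum is positive. Write $\|\psi_\chi\|^2$ for the expectation above, and choose $i$ with $j(i)=j$. By \eqref{parent}, the sum of $\psi_\chi$ along $k$ successive deletions equals
\[
-k+\chi(\w_{\vartheta^k\fp})-\chi(\w_\fp).
\]
Take norms in $L^2(m_i)$. By \eqref{shift}, the bound $m_i\le C\Pb_j$ and ellipticity, we get
\[
k\le Ck\|\psi_\chi\|+C\|\chi\|_{L^2(\Pb_j)}.
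\]
Letting $k\to\infty$ gives $\|\psi_\chi\|\ge1/C$.
\end{proof}

\subsubsection{Proof of Proposition \ref{P2} in Model 1}

Fix a phase $j$. Distinct phases are mutually singular. So there is a function $\Psi$, depending on finitely many coordinates, with $\Eb_j\Psi>\Eb_{j'}\Psi$ for all $j'\ne j$. By (d) and the ergodic theorem, there are sets $\mathcal B_R\subset\Omega$ with $\Pb_j(\mathcal B_R)\to0$ such that, uniformly for $\w\notin\mathcal B_R$, the $P_\w$-law of
\begin{equation}\label{pair}
\Big(R^{-1}\w(X_{\lfloor R^2t\rfloor}),\ R^{-2}\sum_{l<R^2t}\Psi(\theta_{X_l}\w)\Big)_{t\le T}
\end{equation}
converges to that of $(\sigma_jW_t,\,t\,\Eb_j\Psi)_{t\le T}$.

Let $\eps R<k\le AR$ and $k'=\lfloor\eps R/2\rfloor$. Consider $x\in\Gamma_k$ with $\iota(x)=j$. By \eqref{outside}, apart from $o(b^k)$ such vertices, the ancestor of $x$ in $\Gamma_{k'}$ has its type in some $\mathcal C_i$ with $j(i)=j$. Let $[x]$ be the set of left-infinite paths with the same last $k-k'$ edges as the code of $x$. Then $m_i([x])\ge c_0b^{k'-k}$, and at most $Cb^{k'}$ vertices of $\Gamma_k$ give the same set $[x]$. Consequently, the number of these $x$ for which every $\fp\in[x]$ has $\w_\fp\in\mathcal B_R$ is at most
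\[
Cb^k\sum_{i:j(i)=j}m_i(\mathcal B_R)=o(b^k).
\]
These bounds are uniform in $k$, so the exceptional vertices have $\pi_R$-measure $o(1)$.

For each remaining $x$, choose $\fp\in[x]$ with $\w_\fp\notin\mathcal B_R$. Apply Lemma \ref{couple} with $N=k-k'$ and $n=\lceil2TR^2\rceil$, noting that $\Delta_n=o(R)$. It shows that the walks in $\w_x$ and $\w_\fp$ have the same law until time $\tau_\eps\wedge TR^2$. Up to that time they also see the same heights and the same values of $\Psi$. The first coordinate of \eqref{pair}, stopped at level $\eps-k/R$, gives $\mathrm{dist}_R\approx0$.

The second coordinate shows that, for starting points with label $j$,
\[
R^{-2}\sum_{l<\tau_\eps\wedge TR^2}\big(\Psi(\w_{X_l})-\Eb_j\Psi\big)\longrightarrow0\qquad\text{in }Q_R\text{-measure}.
\]
The stopped height is tight, so Lemma \ref{average} gives the same convergence with $\Eb_{\iota(X_l)}\Psi$ in place of $\Eb_j\Psi$. Subtract the two sums. Every term $\Eb_j\Psi-\Eb_{\iota(X_l)}\Psi$ is non-negative, and it is bounded below by a positive constant when $\iota(X_l)\ne j$. The time spent with a different label is therefore $o(R^2)$ in measure. It is at most $TR^2+1$, so it is also $o(R^2)$ in mean. This completes the proof.\qed

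\end{document}
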